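# The cost of guarded transformation and the monotone complexity of parity games

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the worst-case blow-up needed to put a modal μ-calculus formula of closure size $n$ into guarded form. It is $n^{\Theta(\log n/\log\log n)}$. In particular, no polynomial guarded transformation exists, and this needs no complexity assumption. We show that the problem is polynomially equivalent to the monotone circuit complexity of parity games, and we prove matching lower and upper bounds for the latter.

## 1. Introduction

Many constructions for the modal μ-calculus assume that formulas are *guarded*: a modality is passed between any two unfoldings of a fixpoint. This assumption was long believed to cost only a polynomial blow-up, until Bruse, Friedmann and Lange [1] showed that the published analyses were wrong. Kupke, Marti and Venema [2] recast the question in terms of *parity formulas*, which correspond linearly to μ-calculus formulas measured by closure size.

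**Previous results.**

- Every parity formula of size $n$ has a guarded equivalent of size $2^{O(n)}$ [2, Theorem 5].
- A polynomial-*time* guarded transformation would solve parity games in polynomial time [1], [2, Theorem 6]. This gives no lower bound on size. Moreover, polynomial-time algorithms for parity games have now been announced (see [3] and its references; we do not use them).
- The quasipolynomial algorithms [4, 5] reduce parity games to safety games. This yields monotone circuits of size $n^{O(\log n)}$ for parity games and, by the routine Proposition 9 below, guarded equivalents of that size.
- There is a matching $n^{\Omega(\log n)}$ lower bound for separating automata, via universal trees [6]. It does not apply to general monotone circuits.

To my knowledge, no superpolynomial lower bound was known for either guarded equivalents or monotone circuits for parity games.

**Definitions.** A *parity formula* is a finite directed graph with an initial vertex. Each vertex has a priority in $\mathbb N$ and one of the following labels:

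- a literal, $\top$ or $\bot$, with no successor;
- $\vee$ or $\wedge$, with one or two successors;
- $\Diamond$ or $\Box$, with one successor.

Its size is its number of vertices. It is evaluated on a Kripke model by the usual game on pairs (vertex, point). Even moves at $\vee,\Diamond$ and Odd at $\wedge,\Box$. Even wins at true atoms, Odd wins at false atoms, and a stuck player loses. Even wins an infinite play if the largest priority seen infinitely often is even. Each player has a positional strategy that wins on that player's whole winning region [7]. The formula is *guarded* if every cycle contains a modal vertex.

A *parity circuit* is a parity formula with no modalities and no negative literals. Thus it is a parity game in which input bits decide who wins at the sinks, and it computes a monotone Boolean function. An acyclic parity circuit is an ordinary *monotone circuit*.

Let $\mathsf C(n)$ be the least $s$ such that every parity circuit of size at most $n$ has an equivalent monotone circuit of size at most $s$. Let $\mathsf G(n)$ be the least $s$ such that every parity formula of size at most $n$ has a guarded equivalent of size at most $s$.

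**Theorem 1.** $\mathsf C(n)=n^{\Theta(\log n/\log\log n)}$.

**Theorem 2.** $\mathsf G(n)=n^{\Theta(\log n/\log\log n)}$. The lower bound holds for explicit formulas with one proposition letter. It holds even if equivalence is required only on finite models and the guarded formula may use arbitrarily many priorities.

So monotone circuits beat the universal-tree bound, but only by a factor $\Theta(\log\log n)$ in the exponent.

**Corollary 3.**

1. The optimal blow-up of guarded transformation for μ-calculus formulas, with input and output measured by closure size, is $n^{\Theta(\log n/\log\log n)}$.
2. There are formulas of closure size at most $n$ such that *every* equivalent clean (well-named) formula has $n^{\Omega(\log n/\log\log n)}$ subformulas.

The exponential gaps between the two size measures in [1, 2] concern a formula and its alphabetical variants. Part 2 concerns all equivalent formulas.

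**Outline.** Section 3 shows that certain trees of integer comparisons need long decision lists. Section 4 turns such a tree into a small parity circuit, and turns any equivalent monotone circuit back into a decision list. Section 5 proves the upper bound. Section 6 transfers both bounds to guarded formulas.

Throughout, logarithms are binary, $n$ is sufficiently large, and "density" refers to the uniform measure.

## 2. Two standard tools

The first lemma is the density-restoring partition [8], applied sequentially as in [9]. Call a nonempty set $U\subseteq\Sigma^m$ a *$\gamma$-piece with core $I$* if its elements agree on $I$ and, for uniform $x\in U$,
$$\Pr[x_J=v]\le(\gamma/|\Sigma|)^{|J|}\quad\text{for all $J$ disjoint from $I$ and all $v$.}$$

**Lemma 4.** Let $\gamma>1$, $0<\delta<1$ and $A_1,\dots,A_S\subseteq\Sigma^m$. There are sets $A'_t\subseteq A_t$ and a set $E$ of density less than $S\delta$ such that:

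- (a) each $A'_t$ is partitioned into $\gamma$-pieces with cores of size at most $\log(1/\delta)/\log\gamma$;
- (b) $A_t\setminus E\subseteq A'_t$;
- (c) $A'_t\cap A_s\subseteq A'_s$ whenever $s<t$;
- (d) if $A_t\setminus E$ has density greater than $\max(\delta,1/\gamma)$, then some piece of $A'_t$ has empty core.

*Proof.* For $t=1,\dots,S$ in turn, let $R$ be $A_t$ minus all elements discarded so far. While $R$ has density at least $\delta$, choose a maximal $I$ for which some $v$ satisfies $\Pr_{x\in R}[x_I=v]\ge(\gamma/|\Sigma|)^{|I|}$. Move $\{x\in R:x_I=v\}$ from $R$ into $A'_t$.

By maximality this set is a $\gamma$-piece. Its density is at most $|\Sigma|^{-|I|}$, so $\gamma^{|I|}\le1/\operatorname{density}(R)$. This gives (a) and (d).

When the loop stops, discard what remains of $R$. Let $E$ be the set of all discarded elements. Then (b) and (c) hold by construction. ∎

**Lemma 5.** Let a distribution on $[r]^m$ satisfy $\Pr[x_J=v]\le C\theta^{|J|}$ for all $J,v$. Let $W\subseteq[m]\times[r]$ contain each cell independently with probability $p\ge m\theta$. Then with probability at least $1-2Cm\theta/p$, some $x$ in the support has $(j,x_j)\in W$ for all $j$.

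*Proof.* Let $Z$ be $p^{-m}$ times the total mass of such $x$. Then $\mathbb EZ=1$. For independent samples $x,x'$,
$$\mathbb EZ^2\le\sum_Jp^{-|J|}\Pr[x_J=x'_J]\le1+C\big((1+\theta/p)^m-1\big)\le1+2Cm\theta/p .$$
Apply Chebyshev's inequality. ∎

## 3. Comparison trees need long decision lists

A *comparison tree* $T$ is a full binary tree (compare the real games of [10]). Alice holds a number $a_u\in[n]$ and Bob holds a number $b_u\in[n]$ for every inner node $u$. The node *points right* if $a_u\ge b_u$ and *left* otherwise. Following these directions from the root leads to a leaf $T(a,b)$.

A *decision list* for a function $F$ on $X\times Y$ is a sequence of labelled rectangles $A_t\times B_t$ covering $X\times Y$, such that the first rectangle containing $(x,y)$ has label $F(x,y)$. These are the rectangle overlays of [11].

**Proposition 6.** There is an explicit comparison tree with at most $n$ leaves for which every decision list has length $n^{\Omega(\log n/\log\log n)}$.

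*Proof.* Put
$$d=n-2,\qquad m=\lceil2000\log^2n\rceil,\qquad r=10^4m,\qquad K=\Big\lfloor\frac{\log n}{5\log\log n}\Big\rfloor .$$

We define functions $F_k$ on $X_k\times Y_k$. The sets $X_0,Y_0$ are singletons. Given $F_k$, let
$$X_{k+1}=([r]\times[d]\times X_k)^m,\qquad Y_{k+1}=([r]\times[d]\times Y_k)^m .$$
So in each of $m$ *blocks*, each player holds a *slot*, a *value* and a *subinput*. A block *fires* if the two slots are equal and Alice's value is at least Bob's. If $g$ is the first firing block and $\xi,\eta$ are its subinputs, then $F_{k+1}=(g,F_k(\xi,\eta))$. If no block fires, the pair is *silent* and $F_{k+1}=\bot$.

**The tree.** Let $T_0$ be a leaf. The tree $T_{k+1}$ has a leftmost path of $mr$ inner nodes $(g,i)$ in lexicographic order, each with a copy of $T_k$ as its right subtree. At $(g,i)$, a player whose slot in block $g$ is $i$ uses that block's value plus one. Otherwise Alice uses $1$ and Bob uses $n$. In the right subtree they recursively encode their subinputs from block $g$.

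The leaf reached determines $F_{k+1}$, so a decision list for $T_k$ gives one for $F_k$. The tree $T_K$ has at most $(mr+1)^K\le n$ leaves. It therefore suffices to prove the following.

**Claim.** Let $k\le K$, and let $X\subseteq X_k$ and $Y\subseteq Y_k$ have density at least $0.9$. Every decision list for $F_k$ on $X\times Y$ has length at least $(d/2)^k$.

The case $k=0$ is trivial. Suppose the claim holds for some $k<K$, but $F_{k+1}$ has a list of length $S<(d/2)^{k+1}\le n^{\log n}$ on such a set $X\times Y$.

**Step 1: the first silent rectangle.** Apply Lemma 4 to the sets $A_t$ and, separately, to the sets $B_t$, with $\gamma=1.001$ and $\delta=1/(10S)$. All cores have size less than $m/2$.

After the discarded elements are removed, $X$ and $Y$ still have density at least $0.8$. A uniform pair is silent with probability at least $1-m/r$. So by (b), some $A'_t\times B'_t$ contains a silent pair. Take the least such $t$. By (c),
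$$\text{no silent pair in $A'_t\times B'_t$ lies in an earlier rectangle of the list.}\tag{1}$$
In particular, rectangle $t$ has label $\bot$.

Let $U\subseteq A'_t$ and $V\subseteq B'_t$ be pieces, with cores $I$ and $I'$, such that $U\times V$ contains a silent pair. Choose a block $g\notin I\cup I'$, and put $J_0=[m]\setminus(I\cup I'\cup\{g\})$.

**Step 2: isolating block $g$.** Let $W$ be a uniformly random subset of $J_0\times[r]$, and let $\Sigma$ be Alice's block alphabet. An *extension* of $\omega\in\Sigma$ is an $x\in U$ such that:

- $x_g=\omega$;
- in every block of $I'\setminus I$, its slot differs from the slot fixed by $V$;
- in every block $j\in J_0$, its slot $i$ satisfies $(j,i)\in W$.

Define Bob's extensions symmetrically, using the complement of $W$. In any pair of extensions, no block other than $g$ fires. Indeed, the blocks in $I\cap I'$ are as in the silent pair, and in every remaining block other than $g$ the two slots differ.

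Call $\omega$ *typical* if $\Pr_{x\in U}[x_g=\omega]\ge1/(2|\Sigma|)$. These probabilities are all at most $\gamma/|\Sigma|$. So the fraction $f$ of atypical $\omega$ satisfies $1\le f/2+\gamma(1-f)$, which gives $f\le0.002$.

Condition on $x_g=\omega$ for a typical $\omega$. For $J$ disjoint from $I\cup\{g\}$, any prescribed slots on $J$ now have probability at most
$$2\gamma(\gamma/r)^{|J|}\le3(2/r)^{|J|}.$$
The second condition on extensions therefore holds with probability at least $1-6m/r\ge1/2$. Condition on it as well, and apply Lemma 5 on $J_0$ with $C=6$, $\theta=2/r$ and $p=1/2$. It shows that $\omega$ has no extension with probability at most $48m/r<0.005$.

So for each player, the expected fraction of block contents without an extension is below $0.01$. By averaging, fix $W$ and a slot $i$ such that, among contents with slot $i$, the two players' fractions sum to at most $0.02$.

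By Markov's inequality, at least $d/2$ values $s\in[d]$ are *good*, meaning that both sets
$$X^s=\{\xi:(i,s,\xi)\text{ has an extension}\},\qquad Y^s=\{\eta:(i,s,\eta)\text{ has an extension}\}$$
have density at least $0.9$. Fix corresponding extensions $x^{s,\xi}$ and $y^{s,\eta}$.

**Step 3: counting.** For good $s$, the pair $(x^{s,\xi},y^{s,\eta})$ lies in rectangle $t$ and has value $(g,F_k(\xi,\eta))\ne\bot$. Hence its first rectangle precedes $t$. Let $\mathcal R_s$ be the set of these first rectangles. In their original order, they pull back to a decision list for $F_k$ on $X^s\times Y^s$. So $|\mathcal R_s|\ge(d/2)^k$.

If a rectangle belonged to both $\mathcal R_s$ and $\mathcal R_{s'}$ with $s<s'$, it would contain a pair $(x^{s,\xi},y^{s',\eta})$. This pair is silent, contradicting (1). So the sets $\mathcal R_s$ are disjoint, and $S\ge(d/2)^{k+1}$, a contradiction. ∎

## 4. The lower bound in Theorem 1

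Let $T$ be the tree of Proposition 6, with leaf set $\Lambda$. The *meet* of two distinct leaves is their lowest common ancestor. Given $(a,b)$, say that $\ell'$ *beats* $\ell$ if their meet points toward $\ell'$. The leaf $T(a,b)$ beats every other leaf.

### 4.1 The parity circuit

Put $r=n^8$. Play starts at an arbitrary fixed leaf. From a leaf $\ell$ it proceeds as follows.

1. Even chooses $i\in[r]$, and then Odd chooses a leaf $\ell'\ne\ell$. Let $u$ be the meet of $\ell$ and $\ell'$, and let $h$ be its height.
2. Even chooses $\alpha\in[n]$, and then Odd chooses $\beta\in[n]$. These numbers point right if $\alpha\ge\beta$ and left otherwise.
3. If they point toward $\ell$, play ends at the input variable $z_{\ell,i,\ell',\alpha,\beta}$.
4. If they point toward $\ell'$, play moves to $\ell'$. A move to the right passes through a vertex of priority $2nh+2\alpha-1$. A move to the left passes through one of priority $2nh+2\alpha$.

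All other priorities are $0$. With the choices implemented by binary trees, this is a parity circuit of size $O(n^{12})$. Let $f$ be its function.

For $x\in[r]^\Lambda$, let $Z^+(a,x)$ set to $1$ exactly the variables with $i=x_\ell$ and $\alpha=a_u$. For a table $y$ with entries $y(\ell,i)\in\Lambda\setminus\{\ell\}$, let $Z^-(b,y)$ set to $0$ exactly the variables with $\ell'=y(\ell,i)$ and $\beta=b_u$.

**Lemma 7.** $f(Z^+(a,x))=1$ and $f(Z^-(b,y))=0$.

*Proof.* In an infinite play, let $u$ be the lowest common ancestor of the leaves visited infinitely often. The play crosses $u$ infinitely often in both directions, and eventually all its meets are at or below $u$. So the crossings of $u$ determine the winner.

Suppose Even always chooses $i=x_\ell$ and $\alpha=a_u$. Then finite plays end at variables set to $1$. In an infinite play the dominant priority is $2nh+2a_u$, which is even.

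Suppose Odd always chooses $\ell'=y(\ell,i)$ and $\beta=b_u$. Then finite plays end at variables set to $0$. Right moves across $u$ have $\alpha\ge b_u$ and left moves have $\alpha<b_u$. So the dominant priority comes from a right move and is odd. ∎

### 4.2 From a monotone circuit to a decision list

The next proof adapts dag-like lifting [9, 12]. We lift only the pointers $(x,y)$, and keep $(a,b)$ as the input of a decision list.

**Proposition 8.** If $f$ has a monotone circuit of size $S\le n^{\log n}$, then $T$ has a decision list of length at most $(2S)^9$.

*Proof.* Number the gates topologically, with the output last. Put $\gamma=n^4$ and $k=\lfloor\log(2S)/\log\gamma\rfloor$, so that $n^{4k}\le2S$.

A *pattern* $\rho$ is a set of at most $k$ triples $(\ell,i,\ell')$, with $\ell'\neq\ell$ and with distinct first entries. A table $y$ *matches* $\rho$ if $y(\ell,i)=\ell'$ for each triple. There are at most $n^{12k}\le(2S)^3$ patterns.

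**Alice's side.** For each $a$, apply Lemma 4 with $\delta=1/(2S)$ to the sets
$$A_g(a)=\{x:\text{gate $g$ is $1$ on }Z^+(a,x)\}.$$
All cores have size at most $k$. By (d), the output gate has a piece with empty core.

**Bob's side.** For each $b$, process the gates in order. Let $B'_g(b)$ consist of the tables $y$, not yet discarded, for which gate $g$ is $0$ on $Z^-(b,y)$. Call $\rho$ *large at $g$* if the members of $B'_g(b)$ that match it have density at least $(2S)^{-4}$ among all tables. Then discard every member of $B'_g(b)$ that matches a pattern not large at $g$.

Less than half of all tables are ever discarded. So the empty pattern is large at the output gate.

**Witnesses.** A pattern $\rho$ is a *witness at $g$ for $(a,b)$* if:

- (i) some piece of $A'_g(a)$ has as its core the first entries of $\rho$, with $x_\ell=i$ for each $(\ell,i,\ell')\in\rho$;
- (ii) $\rho$ is large at $g$ for $b$;
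- (iii) $\ell'$ beats $\ell$ for each $(\ell,i,\ell')\in\rho$.

The output gate has the empty witness, and a constant gate has no witness.

An input gate $z_{\ell,i,\ell',\alpha,\beta}$ has no witness either. Condition (i) would force $a_u=\alpha$. It would also force $\ell$ into the core, since $x_\ell=i$ throughout the piece. Condition (ii) would then force $b_u=\beta$ and $(\ell,i,\ell')\in\rho$. But $\alpha,\beta$ point toward $\ell$, contradicting (iii).

Let $g$ be an $\wedge$- or $\vee$-gate, and let $\rho$ satisfy (i). Fix a piece $U$ as in (i), depending only on $(a,g,\rho)$. For $x\in U$, let $J(x)$ be the union of the cores of the pieces containing $x$ at the gates that feed $g$. Then $|J(x)|\le2k$. Define
$$H(a,g,\rho)=\Big\{\ell:\Pr_{x\in U}[\ell\in J(x)]>\tfrac12\Big\}.$$
This set has at most $4k$ elements.

**Claim.** If $g$ is the first gate with a witness for $(a,b)$, and $\rho$ is any witness at $g$, then $\ell^*=T(a,b)$ belongs to $H(a,g,\rho)$.

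Suppose not. Then $U'=\{x\in U:\ell^*\notin J(x)\}$ contains at least half of $U$. Let $I$ be the core of $U$, and put $L=\Lambda\setminus(I\cup\{\ell^*\})$. Apply Lemma 5 to the coordinates $L$ of a uniform element of $U'$, with $C=2$, $\theta=n^{-4}$ and $p=n^{-2}$. The failure probability is at most $4/n\le1/2$.

For a uniform table matching $\rho$, the cells of $L\times[r]$ equal $\ell^*$ independently, each with probability at least $1/n$. The set of these cells stochastically dominates the union of $n$ independent random sets of density $p$. So all but a $2^{-n}$ fraction of the tables matching $\rho$ admit an $x\in U'$ with
$$y(\ell,x_\ell)=\ell^*\quad\text{for all }\ell\in L.$$
Since $(2S)^{-4}>2^{-n}$, condition (ii) provides such a pair $(x,y)$ with $y\in B'_g(b)$.

Some gate $g'$ feeding $g$ is $1$ on $Z^+(a,x)$ and $0$ on $Z^-(b,y)$. By Lemma 4(c), $x$ lies in a piece at $g'$. Its core $I'$ omits $\ell^*$, because $x\in U'$. Put
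$$\rho'=\{(\ell,x_\ell,y(\ell,x_\ell)):\ell\in I'\}.$$
This pattern satisfies (i) at $g'$. It satisfies (ii) because $y$ was not discarded at $g'$. It satisfies (iii) because each triple either belongs to $\rho$ or ends in $\ell^*$. So the earlier gate $g'$ has a witness, a contradiction. This proves the claim.

**The list.** Enumerate the following data in increasing order of $g$:

- an $\wedge$- or $\vee$-gate $g$ and a pattern $\rho$;
- a set $H$ of at most $4k$ leaves;
- values of $a_u,b_u$ at the meets of the pairs $\ell,\ell'$ in $\rho$ and at the meets of pairs in $H$, which are at most $5k$ nodes in all.

Keep a choice if these values make (iii) true and make some leaf of $H$ beat all the others. That leaf is its label. Its rectangle consists of the $(a,b)$ that have the specified values, satisfy (i) and (ii), and have $H(a,g,\rho)=H$. This is a rectangle because each condition concerns only $a$ or only $b$.

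By the claim, every $(a,b)$ is covered, and its first rectangle has label $T(a,b)$. The length of the list is at most
$$S\cdot n^{12k}(n+1)^{4k}n^{10k}\le S\,n^{30k}\le(2S)^9 .\qquad∎$$

By Propositions 6 and 8, $f$ needs monotone circuits of size $n^{\Omega(\log n/\log\log n)}$. It has a parity circuit of size $O(n^{12})$. This proves the lower bound in Theorem 1.

## 5. The upper bound in Theorem 1

Let a parity circuit of size $n$ compute a nonconstant function $f$. We may take its priorities in $\{1,\dots,d\}$ with $d=O(n)$.

We use the Karchmer–Wigderson method [13] in Razborov's local-search form [14]. Alice holds $x\in f^{-1}(1)$ and a positional winning strategy for Even on $x$. Bob holds $y\in f^{-1}(0)$ and one for Odd on $y$. Call a vertex *live* if it is reachable under each of the two strategies. A live sink is a variable that is $1$ in $x$ and $0$ in $y$.

### 5.1 A decreasing word

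We start from the usual progress measures [15]. Let $p$ be odd and let $v$ be reachable under Alice's strategy. Consider the paths from $v$ that follow her strategy and contain no priority above $p$. Alice records the maximum number of priority-$p$ vertices on such a path. This is at most $n$, since her strategy allows no cycle whose largest priority is odd. If there is no such path, or $v$ is unreachable, she records $0$. Bob does the same for even $p$.

List these $d$ numbers by decreasing priority to form a word $w(v)$. We call its positions *depths*. Each depth is *owned* by one player. A player's own word is $w(v)$ with the other player's entries blanked.

Let $v$ be a live non-sink of priority $p$, and let $v'$ be its successor under the two strategies. Then $v'$ is live. From $v$ to $v'$, the entries for priorities above $p$ do not increase, and the entry for $p$ decreases. Hence $w(v')<w(v)$ lexicographically.

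The rest of the proof compresses this potential to $O(\log^2n/\log\log n)$ bits that the players can verify separately.

### 5.2 Phases and codes

Put $m=\lceil\sqrt{\log n}\rceil$. We associate a sequence of *phases* with each vertex $v$. A phase has a set $P$ of Alice's words and a set $Q$ of Bob's words. In the first phase these are the sets of all their words.

A prefix of one of Alice's words is *heavy* if more than $|P|/m$ words of $P$ begin with it, and *light* otherwise. The same definition applies to Bob, using $Q$. Let $t$ be the least depth at which one of the two words of $v$ has a light prefix. That prefix necessarily belongs to the owner of $t$.

If there is no such depth, put $t=d+1$ and stop. Otherwise the next phase keeps the words of $P$ and $Q$ that agree with those of $v$ through depth $t$. This divides $|P||Q|$ by at least $m$. So there are $O(\log n/\log\log n)$ phases.

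Fix a phase. A depth $j$ is *branching* if its owner has a heavy prefix of length $j-1$ with two heavy one-step extensions. Each player's heavy prefixes form a tree with fewer than $m$ leaves. So each player has fewer than $m$ branching depths.

For $j\le\min(t,d)$, consider the one-step extensions of the owner's length-$(j-1)$ prefix at $v$. Put
$$c_j=2\cdot\#\{\text{heavy extensions smaller than that of }v\}+[\text{the extension of $v$ is heavy}].$$
For $j>t$ put $c_j=1$. At a non-branching depth $j$, we have $c_j=1$ if $j\ne t$, and $c_j\in\{0,2\}$ if $j=t$.

The *code* of $v$ in this phase is obtained from $c_1\dots c_d$ as follows.

- Keep the entries at branching depths.
- Replace each possibly empty run before, between or after them by one integer. This integer is $(c_t-1)(d+1-t)$ if the run contains $t$, and $0$ otherwise.
- Append the entry $w(v)_t$, or $0$ if $t=d+1$.

A run consists of $1$s with at most one $0$ or $2$. So replacing the runs preserves lexicographic order.

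**Observation.** Suppose $w(v')<w(v)$, with first difference at depth $j$. Let $i$ be the first phase of $v$ with $t\ge j$. Then the earlier phases of $v$ and $v'$ coincide, and in phase $i$ the code of $v'$ is lexicographically smaller than that of $v$.

Indeed, the earlier phases depend only on entries before depth $j$. In phase $i$, both vertices have the same $P$ and $Q$, both have $t\ge j$, and their digits agree before $j$. Moreover $c_j(v')\le c_j(v)$, with equality only if both extensions are light. In that case both vertices have $t=j$, all their digits agree, and the appended entry decides.

### 5.3 States

Storing the branching depths of all phases would be too expensive. We store only a guess at how they interleave.

A *guess* is a string over $\{A,B\}$ with one $A$ for each of Alice's branching depths and one $B$ for each of Bob's. It assigns ranks $1,2,\dots$ to these depths, in increasing order for each player. Put
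$$s_A=\sum_j\operatorname{rank}(j)\cdot j,$$
summed over Alice's branching depths, and define $s_B$ likewise. By the rearrangement inequality, **the true interleaving is the unique guess that maximises $s_A+s_B$**.

A *record* of a phase consists of:

- the depth $t$ and, if $t\le d$, the numbers $c_t$ and $w(v)_t$;
- for each player, the list of pairs $(c_j,\operatorname{sign}(j-t))$ over that player's branching depths $j$, in order;
- a guess, together with its $s_A$ and $s_B$.

A record has $O(m\log m+\log n)=O(\log n)$ bits. When the guess is true, the record determines the code. Extend this map arbitrarily to assign a code to every record.

A *state* is a vertex followed by $O(\log n/\log\log n)$ records. It is *valid* for $(x,y)$ if the vertex is live and the records describe its phases. The guesses need not be true.

The pairs for which a state is valid form a rectangle. Indeed, given the depths $t$, Alice can compute her sets $P$ and check all her data. In particular, she checks that her prefix of length $t-1$ is heavy and, if she owns $t$, that her prefix of length $t$ is light. Bob does the same.

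The *potential* of a state is the sequence of pairs $(-s_A-s_B,\ \text{code})$ over its records. Potentials are ordered lexicographically.

### 5.4 The circuit

From a valid state at a non-sink $v$, the players run the following protocol.

1. The player who moves at $v$ announces $v'$.
2. Each player announces the first depth, if any, at which their own words for $v$ and $v'$ differ. This determines the phase $i$ of the Observation.
3. They keep the records before phase $i$.
4. They exchange their branching depths for phase $i$, and compute the record of $v'$ there with the true guess.
5. They compute the later records of $v'$, each with the guess "all $A$ before all $B$".

Step 4 costs $O(m\log n)$ bits. Each later record costs $O(\log n)$ bits: each player announces their first light depth and then their part of the record. The total is at most some $b=O(\log^2n/\log\log n)$.

The new state is valid and has smaller potential. If the old guess in phase $i$ was false, then $s_A+s_B$ has increased. If it was true, then $s_A+s_B$ is unchanged, and the code has decreased by the Observation.

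Say that a gate *separates* a rectangle $A\times B$ if it is $1$ on $A$ and $0$ on $B$. If one side is empty, a constant gate does this. We build a separating gate for each state, in increasing order of potential.

At a live sink we use its variable. At any other state we work upward through the protocol tree, restricted to the state's rectangle. Its leaves use the gates of states already treated. A bit sent by Alice becomes an $\vee$-gate, and a bit sent by Bob becomes an $\wedge$-gate.

Finally, we treat in the same way a protocol that computes a valid state at the initial vertex, as in step 5. Its root separates $f^{-1}(1)\times f^{-1}(0)$, so it computes $f$. There are $2^{O(b)}$ states, each contributing $2^{O(b)}$ gates. This completes the proof of Theorem 1. ∎

## 6. Guarded formulas and monotone circuits

**Proposition 9.** $\mathsf G(n)\le n\,\mathsf C(n^2)$.

*Proof.* Let $\Phi$ have $n$ vertices. For each vertex $v$, form a parity circuit that plays $\Phi$ from $v$ until it reaches a modal or atomic vertex. Its vertices are pairs $(u,p)$, where $p$ is the largest priority seen so far, and $(u,p)$ has the priority of $u$. The pairs with $u$ modal or atomic are its input variables. Let $C_v$ be an equivalent monotone circuit of size at most $\mathsf C(n^2)$.

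Take the disjoint union of the $C_v$, and give each input $(u,p)$ the label of $u$. If $u$ is modal with successor $u'$, give that input priority $p$ and an edge to the root of $C_{u'}$. All other priorities are $0$. Start in the circuit for the initial vertex of $\Phi$. The resulting formula is guarded.

Suppose Even has a positional winning strategy $\sigma$ from $(v,s)$ in $\Phi$. Set to $1$ exactly the inputs $(u,p)$ reachable under $\sigma$ while play stays at the point $s$. The parity circuit for $v$ accepts this assignment, so $C_v$ does too. In $C_v$ she can therefore force play to one of these inputs or to $\top$.

She repeats this after each modal step, and follows $\sigma$ at modal vertices. Unless she wins at $\top$, the resulting play corresponds segment by segment to a $\sigma$-play with the same largest priority in each segment. So she wins. The argument for Odd is dual. ∎

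The converse is less direct, because a guarded formula may use negative literals and so compute non-monotonically. We overcome this by making the inputs to $f$ distinguishable only through well-foundedness.

**Proposition 10.** Let a parity circuit of size $N$ compute a nonconstant function $f$. There is a parity formula $\Phi_f$ of size $O(N)$, with one proposition letter, such that the following holds. If a guarded formula of size $s$ agrees with $\Phi_f$ on finite models, then $f$ has a monotone circuit of size $O(s^3N)$.

*Proof.* Let $f$ have $m\le N$ variables. Define
$$\Phi_f=\mu X.\,\Box f(\theta_1,\dots,\theta_m),\qquad\theta_1=\Diamond(q\wedge X),\qquad\theta_{e+1}=\Diamond(\bar q\wedge\theta_e).$$
As a graph, $X$ is a $\Box$-vertex whose priority is odd and larger than all others. It leads into the parity circuit, in which input $e$ is replaced by $\theta_e$.

**The models.** Call the points satisfying $q$ *hubs*. A *block* is a path $b_1\to\dots\to b_m$ of non-hubs, with one further edge from each $b_e$ to a hub. We call this edge *exit $e$*. A block is attached to a hub by an edge from that hub to $b_1$. Evaluating $\theta_e$ at $b_1$ amounts to evaluating $X$ at the target of exit $e$.

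Take hubs $h_0,\dots,h_{2^s}$. For $i<j$ and $z\in\{0,1\}^m$, let $B(i,j,z)$ be a block whose exit $e$ leads to $h_i$ if $z_e=1$, and to $h_j$ if $z_e=0$. Form a finite model $M$ by attaching $B(i,j,z)$ to $h_j$ for all $i<j$ and all $z\in f^{-1}(1)$.

The formula $\Phi_f$ holds at every hub of $M$. In each block, Even can either win inside the parity circuit or force an exit to a lower hub.

Let $\Psi$ be the guarded formula. The *type* of a hub $h$ is the set of vertices $v$ of $\Psi$ such that Even wins from $(v,h)$ in $M$. Two hubs $h_i,h_j$ with $i<j$ have the same type $\tau$. This type contains the initial vertex of $\Psi$.

For any $z$, let $M_z$ be $M$ with a fresh copy of $B(i,j,z)$ attached to $h_j$. If $f(z)=0$, then $\Phi_f$ fails at $h_j$ in $M_z$. Indeed, Odd always enters the new block, and either wins inside the parity circuit or returns to $(X,h_j)$ forever.

**The circuit.** Fix a positional strategy $\sigma$ that wins for Even throughout her winning region for $\Psi$ on $M$. For each $\Box$-vertex $v\in\tau$, let $R_v$ be the set of pairs $(p,v')$ with the following property: some $\sigma$-path of positive length leads from $(v,h_j)$ to $(v',h_j)$ and has largest priority $p$, not counting its last position. Every such $v'$ belongs to $\tau$.

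Define a game $\Gamma_v(z)$. It starts with Odd's move from $(v,h_j)$ into a block, and follows the evaluation game of $\Psi$ until an exit is taken. Suppose play takes exit $e$ and arrives at vertex $v'$, having previously seen largest priority $p$. Then Even wins exactly if
$$(p,v')\in R_v\qquad\text{or}\qquad\big(z_e=1\text{ and }v'\in\tau\big).$$

A position of this game specifies a vertex of $\Psi$, a point or exit of the block, and a priority. The arena does not depend on $z$. It is acyclic, because $\Psi$ is guarded and the block is a path. So $\Gamma_v$ is a monotone circuit in $z$ of size $O(s^2m)$.

Let $C$ be the conjunction of the $\Gamma_v$ over all $\Box$-vertices $v\in\tau$. We show that $C$ computes $f$.

Suppose $f(z)=1$. Then $B(i,j,z)$ is already in $M$, and Even follows $\sigma$ in it. An exit to $h_j$ gives $(p,v')\in R_v$. An exit to $h_i$ gives $z_e=1$ and $v'\in\tau$. So $C(z)=1$.

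Suppose $C(z)=1$. In the game for $\Psi$ at $h_j$ in $M_z$, Even follows $\sigma$, except that when Odd enters the new block from $(v,h_j)$ she follows her winning strategy for $\Gamma_v(z)$. Every exit arrives at a vertex in $\tau$. So whenever play is at a point of $M$, it is in her winning region for $M$. In particular, she wins all finite plays.

If play exits to $h_i$, it never returns to $h_j$, and $\sigma$ wins. If it exits to $h_j$, then $z_e=0$, so $(p,v')\in R_v$. That excursion through the new block can be replaced by a $\sigma$-path in $M$ with the same endpoints and the same largest priority. Replacing all such excursions gives a $\sigma$-play with the same largest priority seen infinitely often. So she wins the infinite plays too.

Thus $\Psi$, and hence $\Phi_f$, holds at $h_j$ in $M_z$. This forces $f(z)=1$. ∎

**Proof of Theorem 2.** The upper bound follows from Proposition 9 and Theorem 1. For the lower bound, apply Proposition 10 to the parity circuit of Section 4. ∎

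**Proof of Corollary 3.** There are linear translations in both directions between parity formulas and μ-calculus formulas measured by closure size [2, Theorems 2 and 3]. They preserve guardedness [2, Section 10]. This gives part 1.

A clean formula with $s$ subformulas has an equivalent guarded parity formula of size $O(s^2)$ [2, Theorems 1 and 7]. So the formulas witnessing Theorem 2 give part 2. ∎

## 7. Scope

Our bounds concern size, and we make no claim about the time needed to construct the circuits of Section 5. For alternating automata, size includes the transition conditions as well as the states. Proposition 10 uses branching models, so it does not give a lower bound over words. The cost of guarded transformation when both input and output are measured by their number of subformulas remains open.
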